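\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[T1]{fontenc}

\theoremstyle{definition}
\newtheorem{defs}{Definition}[section]

\theoremstyle{plain}
\newtheorem{prop}[defs]{Proposition}
\newtheorem{lem}[defs]{Lemma}
\newtheorem{ths}[defs]{Theorem}
\newtheorem{cor}[defs]{Corollary}
\newtheorem*{NNths}{Theorem}
\newtheorem*{MT}{Main Theorem}

\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\bd}{\partial\Gamma}

\title[The boundary of the fine curve graph]{The boundary of the fine curve graph is a Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57K20. Secondary: 20F67, 57N20, 54C55}
\keywords{Fine curve graph, Gromov boundary, absolute retract, Hilbert space}

\begin{document}

\begin{abstract}
We prove that the Gromov boundary of the fine curve graph of a closed orientable surface of positive genus is homeomorphic to the separable Hilbert space. In particular it is contractible and homogeneous, and its topological type does not depend on the genus. We also show that each ball of a visual metric contracts inside a ball of comparable radius.
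\end{abstract}

\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

The fine curve graph of a closed surface has one vertex for each essential simple closed curve, rather than for each isotopy class. Bowden, Hensel and Webb \cite{BHW} introduced it, proved that it is hyperbolic, and used it to construct quasi-morphisms on the identity component of the diffeomorphism group. Points of its Gromov boundary are related to foliations and to the dynamics of surface homeomorphisms in \cite{BHMMW,BHW2}. Our subject is the topology of this boundary.

For the usual curve graph, the boundary is the space of ending laminations \cite{Kl}. Hensel and Przytycki \cite{HP} conjectured that it is a N\"obeling space, a question also raised by Bestvina and Bromberg. They proved this for the five-punctured sphere. Gabai \cite{Ga} proved it for all punctured spheres, and obtained connectivity in a range of degrees for the other surfaces.

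Much less is known for the fine curve graph. Long and Tan \cite{LT} proved that its boundary is non compact and linearly connected. Jia and Long \cite{JL} found subspaces of arbitrarily large dimension in boundaries of fine curve graphs. To our knowledge, it was not known whether the boundary is simply connected.

We determine its homeomorphism type.

\begin{MT}
Let $S$ be a closed orientable surface of genus at least one. The Gromov boundary of the fine curve graph of $S$ is homeomorphic to the Hilbert space $\ell^2$.
\end{MT}

Since $\ell^2$ is the infinite-dimensional counterpart of the N\"obeling spaces, this is the analogue of the Hensel--Przytycki conjecture for fine curve graphs, in every genus. We make no claim about the original conjecture.

\begin{cor}\label{cor:top}
The boundary is contractible and topologically homogeneous. It contains a closed copy of every Polish space, and its homeomorphism type is unchanged when countably many compact sets are removed.
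\end{cor}

The main step is quantitative.

\begin{prop}\label{prop:retract}
Equip the boundary $X$ with a visual metric. There is a constant $\Lambda$ such that, for any isometric embedding of $X$ in a separable Banach space $E$, there is a continuous retraction $f:E\to X$ with $\|f(y)-y\|\leq \Lambda\dist(y,X)$ for all $y\in E$.
\end{prop}

\begin{cor}\label{cor:balls}
Each ball of radius $r$ in $X$ is contractible inside the concentric ball of radius $(1+\Lambda)r$.
\end{cor}

Our argument has a parallel in Boissy's study of the neighborhood of the boundary of a stratum of quadratic differentials \cite{Bo}. He uses \emph{hole transport}, a surgery of Masur and Zorich that takes place in a thin neighborhood of a closed path. The resulting surface depends on the path. However, its location near the boundary does not, because the surgery leaves some combinatorial data intact. He also passes from one way of degenerating to another by performing two surgeries on the same surface. We use no theorem of \cite{Bo}, but our scheme is similar. Our surgery carries a point around a closed path, the intact data is an isotopy class relative to a finite set, and we perform arbitrarily many surgeries at once. The main difficulty is to get estimates that are independent of their number.

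\subsection{Basic definitions}\label{basic}

We fix $S$ as in the Main Theorem, with an auxiliary Riemannian metric. A \emph{curve} is a smoothly embedded circle that is not null-homotopic. A \emph{disc} is a smoothly embedded closed disc.

Let $\Gamma$ be the graph whose vertices are the curves, two curves being adjacent if they are transverse and have at most one common point. We denote by $d$ its distance. Diffeomorphisms of $S$ act on $\Gamma$ by isometries. One often uses topological curves, or, in genus at least two, joins only disjoint curves. These variants are quasi-isometric to $\Gamma$ and have the same boundary (see \cite{BHW,BHMMW}). For instance, in genus at least two, two curves that cross once are both disjoint from the boundary of a one-holed torus.

\begin{NNths}[J. Bowden, S. Hensel, R. Webb \cite{BHW}]
The graph $\Gamma$ is connected and Gromov hyperbolic, and some diffeomorphisms act on it as hyperbolic isometries. In particular its boundary $\bd$ is not empty.
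\end{NNths}

We will use three elementary facts.
\begin{itemize}
\item[(E1)] Adjacency is stable under $C^1$-small perturbations. All the curves lying in a thin annular neighborhood of a given curve are disjoint from one same curve, so their mutual distances are at most~$2$.
\item[(E2)] Transverse pairs of curves with at most two common points are at uniformly bounded distance, since there are finitely many such pairs up to diffeomorphism.
\item[(E3)] Let $N\subset S$ be a compact connected subsurface whose boundary circles all bound discs. Then either $N$ lies in one of these discs, or $S$ is obtained by attaching these discs to $N$. In the second case $\pi_1(N)\to\pi_1(S)$ is onto.
\end{itemize}

For hyperbolic spaces we refer to \cite{BH,BS}. We denote by $[u,v]$ a geodesic of $\Gamma$, and by
\[(u|v)_c=\tfrac12\bigl(d(c,u)+d(c,v)-d(u,v)\bigr)\]
the Gromov product, extended as usual to $\Gamma\cup\bd$. It is $1$-Lipschitz in each variable that lies in $\Gamma$. We fix a base curve $o$ and write $(\cdot|\cdot)$ for $(\cdot|\cdot)_o$. We also fix an integer $\delta\geq1$ such that geodesic triangles are $\delta$-slim and
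\begin{gather*}
(u|v)_c\leq d(c,[u,v])\leq (u|v)_c+\delta,\\
(\xi|\zeta)_c\geq\min\{(\xi|\eta)_c,(\eta|\zeta)_c\}-\delta
\end{gather*}
for all curves $c,u,v$ and all $\xi,\eta,\zeta\in\Gamma\cup\bd$. For $\varepsilon>0$ small enough, there is a \emph{visual metric} $\rho$ on $\bd$ with
\begin{equation}\label{visual}
\tfrac12 e^{-\varepsilon(\xi|\eta)}\leq\rho(\xi,\eta)\leq e^{-\varepsilon(\xi|\eta)}.
\end{equation}
Another visual metric would only change the constants below. The metric $\rho$ is complete \cite[Proposition 6.2]{BS}.

The space $\bd$ is also separable. Indeed, by (E1) there is a countable $2$-dense set of curves. For each $c$ in this set and each integer $m$, choose a point $\xi\in\bd$ with $(c|\xi)\geq m$, if there is one. The chosen points are dense.

The next lemma is known (see \cite{BHMMW,LT}). We include its short proof in the appendix.

\begin{lem}\label{continuity}
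Let $h_n$ and $h$ be diffeomorphisms such that $h_n\to h$ uniformly, and let $\xi_n\to\xi$ in $\bd$. Then $h_n\xi_n\to h\xi$.
\end{lem}

\subsection{Characterization of the Hilbert space}

Let $I^\infty$ be the Hilbert cube. Given an open cover $\mathcal U$ of a space $X$, two maps $f,g$ with values in $X$ are \emph{$\mathcal U$-close} if, for each $y$, some element of $\mathcal U$ contains both $f(y)$ and $g(y)$. A family of subsets is \emph{discrete} if each point of $X$ has a neighborhood that meets at most one of them. We say that $X$ has the \emph{discrete approximation property} if, for each open cover $\mathcal U$ and each sequence of continuous maps $f_n:I^\infty\to X$, there are continuous maps $g_n$, $\mathcal U$-close to $f_n$, whose images form a discrete family.

\begin{NNths}[H. Toru\'nczyk \cite{To1,To2}]
A separable completely metrizable absolute retract with the discrete approximation property is homeomorphic to $\ell^2$.
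\end{NNths}

Recall that a retract of a Banach space is an absolute retract \cite{Du}.

\subsection{Neighborhood of a boundary point, depth of a disc}

We fix a point $x\in S\setminus o$.

\begin{defs}
For a disc $D$, we denote by $Q(D)$ the set of curves disjoint from $D$. The \emph{depth} of $D$ is
\[\dep(D)=d(o,Q(D)).\]
\end{defs}

We will see that $Q(D)$ is quasiconvex. So, if $D$ has depth $R$, all the geodesics from $o$ to $Q(D)$ stay together for a time about $R$, and $D$ singles out a region of $\bd$ of diameter at most a constant times $e^{-\varepsilon R}$. We will locate boundary points by discs containing $x$, instead of locating them by curves.

\subsection{Example on the flat torus}

This example only serves as motivation. On $\mathbb R^2/\mathbb Z^2$, closed geodesics whose slopes tend to an irrational number $\alpha$ converge to a point of $\bd$. Any two of them with different slopes cut the torus into discs, so surgeries performed along both have no reason to fix a curve.

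Now fix $L$, and consider segments of length $L$ that start from $x$. If their slopes are close enough to $\alpha$, they all lie in one thin embedded triangle, however many they are. All the surgeries performed near these segments then fix a common curve. Proposition~\ref{merge} and Corollary~\ref{star} extend this observation to arbitrary boundary points.

\subsection{Reader's guide}

The proof has four steps.
\begin{enumerate}
\item In section \ref{discs}, we show that any finite number of discs that contain $x$ and point in nearly the same direction miss a common curve.
\item In section \ref{transport}, we define transport along the boundary of a disc. In a product of transports, one factor of large amplitude forces geodesics to visit a set $Q(D')$, and the other factors cannot bring this set closer to $o$.
\item In section \ref{AR}, we use products of transports to build maps to $\bd$ with prescribed approximate values. This gives Proposition~\ref{prop:retract}.
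\item In section \ref{DAP}, we use transports along chains of small discs to prove the discrete approximation property.
\end{enumerate}

\section{Families of curves defined by a disc}\label{discs}

The projection defined here is a version of the subsurface projection of Masur and Minsky \cite{MM}; see \cite{LT} for such projections in the fine setting. The first half of the proof of Lemma~\ref{two} is modelled on Leininger's proof of the inequality of Behrstock \cite{Be}. The constants in this section do not depend on the discs.

\subsection{Projection to $Q(D)$}

Let $D$ be a disc. Consider a smooth embedded arc $e$ that meets $D$ exactly at its two ends, transversely to $\partial D$. A \emph{closing} of $e$ is a smooth circle formed by $e$ and a chord of $D$. We say that $e$ is a \emph{piece} if its closings are not null-homotopic. A curve of $Q(D)$ is also called a piece, and is its own closing.

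If the piece $e$ is an arc, a regular neighborhood of $D\cup e$ is an annulus bounded by two curves. Hence all the closings of $e$ are adjacent to one same element of $Q(D)$.

Each curve $u$ transverse to $\partial D$ contains a piece. This is clear if $u$ misses $D$. Otherwise, the image of $u$ under the homotopy equivalence $S\to S/D$ is the product of the loops given by the arcs of $u$ outside $D$, and one of them is nontrivial. We choose a piece in $u$ and one of its closings, which we denote by $\pi(u)$.

\begin{lem}\label{proj}
There is a constant $C_0$ with the following property. If two pieces are disjoint, or are contained in adjacent curves, then their closings are at distance at most $C_0$. Moreover $d(\pi(u),\pi(v))\leq C_0\,d(u,v)$ for all curves $u,v$ transverse to $\partial D$.
\end{lem}

\begin{proof}
Two closings of the same piece are at distance at most $2$. For two pieces as in the statement, we can choose the chords so that the closings are transverse and have at most two common points. So the first claim follows from (E2). For the second one, use (E1) to make all the vertices of a geodesic $[u,v]$ transverse to $\partial D$.
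\end{proof}

\begin{prop}\label{qconvex}
There is a constant $C$ such that, for each disc $D$ and all $u,v\in Q(D)$, any geodesic $[u,v]$ lies in the $C$-neighborhood of $Q(D)$, and
\[(u|v)\geq\dep(D)-C.\]
\end{prop}

\begin{proof}
Join two elements of $Q(D)$ by an edge when their distance in $\Gamma$ is at most $C_0+2$, and let $d'$ be the resulting distance. The map $\pi$ is the identity on $Q(D)$ and takes its values within distance $1$ of $Q(D)$. Projecting a geodesic therefore gives $d'\leq d$, while $d\leq (C_0+2)d'$ by definition. So the geodesics of $d'$ are uniform quasi-geodesics of $\Gamma$. The first claim follows from the stability of quasi-geodesics. The second follows from $(u|v)\geq d(o,[u,v])-\delta$, after increasing $C$.
\end{proof}

\subsection{Merging discs}

\begin{lem}\label{two}
For each $r$ there is $r'\geq r$ with the following property. Let $D,D'$ be discs that intersect, and let $a,b$ be curves with $d(a,b)>r'$. Assume that $a$ and $b$ are both within distance $r$ of $Q(D)$ and of $Q(D')$. Then there is a disc $D''\supset D\cup D'$ such that $a$ and $b$ are within distance $r'$ of $Q(D'')$.
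\end{lem}

\begin{proof}
Choose $u,v\in Q(D')$, transverse to $\partial D$, within distance $r+2$ of $a$ and $b$ respectively. Enlarge $D'$ slightly, so that $\partial D'$ is transverse to $\partial D$ and $D'$ still misses $u$ and $v$. Let $\pi$ be the projection associated to $D$. There is an element of $Q(D)$ within distance $r$ of $a$, and it is fixed by $\pi$. The same holds for $b$. By Lemma~\ref{proj},
\[d(\pi(u),a)\leq r_1\quad\text{and}\quad d(\pi(v),b)\leq r_1,\qquad\text{where } r_1=r+C_0(2r+2).\]
We put $r'=2r_1+2C_0+1$.

Assume that some loop of $D\cup D'$ is not null-homotopic in $S$. Then some path in the closure of $D'\setminus D$, with ends on $\partial D$, gives a nontrivial loop of $S/D$. Paths of $D'$ with the same ends are homotopic, so we can replace this path by a piece $e\subset D'$. The pieces contained in $u$ and in $v$ are disjoint from $e$. Hence $d(\pi(u),\pi(v))\leq2C_0$ and $d(a,b)\leq r'$, a contradiction. So every loop of $D\cup D'$ is null-homotopic in $S$.

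We claim that there is a curve $u'$ disjoint from $D\cup D'$ such that $d(u',\pi(u))\leq1$. If $u$ misses $D$, take $u'=u$. Otherwise let $e_u\subset u$ be the piece that defines $\pi(u)$. It is disjoint from $D'$, so the image of $\pi_1(D\cup D'\cup e_u)$ in $\pi_1(S)$ is cyclic and nontrivial. Since $\pi_1(S)$ is not cyclic, (E3) shows that some boundary circle $u'$ of a regular neighborhood of $D\cup D'\cup e_u$ is a curve. This proves the claim. We define $v'$ in the same way.

Finally, take a regular neighborhood of $D\cup D'$ that misses $u'$ and $v'$. By (E3) it lies in a disc $D''$ bounded by one of its boundary circles. The curves $u',v'$ miss $\partial D''$ and are not null-homotopic, so they belong to $Q(D'')$. They are within distance $r_1+1$ of $a$ and $b$.
\end{proof}

\begin{prop}\label{merge}
For each $N\geq2$ there is a constant $K_N$ with the following property. Let $D_1,\dots,D_N$ be discs with connected union and depth at most $L$. Assume that there are curves $v_j\in Q(D_j)$ such that
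\[(v_j|v_l)\geq L+K_N\qquad\text{for all } j\neq l.\]
Then $D_1\cup\dots\cup D_N$ is contained in a disc.
\end{prop}

\begin{proof}
We can assume that $L$ is an integer, and we take for $K_N$ an integer larger than $3\delta+2$. Note that $d(o,v_1)\geq(v_1|v_2)$, so the inequality also holds for $j=l=1$. Let $a$ and $b$ be the vertices of $[o,v_1]$ at distance $L+2\delta+1$ and $L+K_N-\delta-1$ from $o$. Choose $u_j\in Q(D_j)$ with $d(o,u_j)\leq L$.

Let $p\in\{a,b\}$. Since $d(o,[v_1,v_j])\geq L+K_N$, the vertex $p$ is at distance more than $\delta$ from $[v_1,v_j]$. So it is within $\delta$ of a point $p'\in[o,v_j]$. We have $d(o,p')>L+\delta$, so $p'$ is at distance more than $\delta$ from $[o,u_j]$, and is therefore within $\delta$ of $[u_j,v_j]$. By Proposition~\ref{qconvex}, both $a$ and $b$ are within distance $r=2\delta+C$ of every $Q(D_j)$.

Order the discs so that each one meets the union of the previous ones, and apply Lemma~\ref{two} $N-1$ times. This is possible as soon as $d(a,b)=K_N-3\delta-2$ exceeds the number obtained from $r$ by $N-1$ iterations of $r\mapsto r'$.
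\end{proof}

The constant $K_N$ depends on $N$. When the discs have a common point, the case $N=2$ is enough, by the following observation.

\begin{cor}\label{star}
Let $D_1,\dots,D_N$ be discs that contain $x$, with boundaries in general position. Assume that there are curves $v_j\in Q(D_j)$ such that
\[(v_j|v_l)\geq\max\{\dep(D_j),\dep(D_l)\}+K_2\qquad\text{for all } j\neq l.\]
Then some curve is disjoint from $D_1\cup\dots\cup D_N$.
\end{cor}

\begin{proof}
Fix a lift $\tilde x$ of $x$ to the universal cover of $S$, and lift each $D_j$ so that $x$ is sent to $\tilde x$. By Proposition~\ref{merge}, each union $D_j\cup D_l$ lies in a disc, so the lifts of $D_j$ and $D_l$ agree on $D_j\cap D_l$. Hence they define a continuous lift of the whole union, and all its loops are null-homotopic in $S$. By (E3), a regular neighborhood of the union lies in a disc. The complement of a disc contains a curve.
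\end{proof}

\subsection{Construction of a disc from a curve}

\begin{lem}\label{exists}
Let $v$ be a curve that does not contain $x$, and assume that $0\leq R\leq d(o,v)-K_2$. There is a disc $D$, with $x$ in its interior, such that $v\in Q(D)$ and $|\dep(D)-R|\leq1$.
\end{lem}

\begin{proof}
By an isotopy of a parallel copy of $v$, we get a curve $e$ that contains $x$ and is disjoint from $v$. Cover $e$ by two discs disjoint from $v$: a small disc $D'$ that misses $o$, and a thin neighborhood $D_1$ of the rest of $e$, with $x$ in its interior. We have $\dep(D')=0$, and $D_1\cup D'$ is not contained in a disc. Proposition~\ref{merge}, applied with $v_1=v_2=v$, gives $\dep(D_1)>d(o,v)-K_2\geq R$.

Choose an isotopy $(h_t)_{t\in[0,1]}$ of $S$, with $h_1$ the identity, such that the discs $D_t=h_t(D_1)$ lie in $D_1$ and contain $x$ in their interior, and such that $D_0$ misses $o$. Then $v\in Q(D_t)$ and
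\[\dep(D_t)=d(h_t^{-1}(o),Q(D_1)).\]
By (E1), along a fine enough subdivision of $[0,1]$, this number varies by steps of size at most $2$. It starts at $0$ and ends above $R$, so one of its values is within $1$ of $R$.
\end{proof}

\section{Transport along the boundary of a disc}\label{transport}

\subsection{The basic surgery}

Fix a smooth function $\beta:[0,1]\to[0,1]$ that vanishes near $0$ and $1$ and satisfies $\beta(1/2)=1$.

\begin{defs}
A \emph{collar} of a disc $D$ is a smoothly embedded annulus $A=\mathbb R/\mathbb Z\times[0,1]$ such that $A\cap D=\partial D=\mathbb R/\mathbb Z\times\{0\}$. Its \emph{radii} are the arcs $\{\theta\}\times[0,1]$. The \emph{transport of amplitude $t$} along $\partial D$ is the diffeomorphism $\varphi^t$ that is the identity outside $A$ and is given on $A$ by
\[\varphi^t(\theta,s)=(\theta+t\beta(s),s).\]
\end{defs}

So a point of the middle circle is carried $t$ times around $D$, and drags with it every curve that crosses the collar. We measure this by a winding number, as for the annular projections of \cite{MM}.

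A \emph{crossing arc} is an embedded arc that goes from $\{s=0\}$ to $\{s=1/2\}$ and whose interior lies in $\{0<s<1/2\}$. Its \emph{winding} is $\omega(\gamma)=\int_\gamma d\theta$. We have $\omega(\varphi^t\gamma)=\omega(\gamma)+t$. A curve cannot be contained in the disc $D\cup A$, so each curve that is not in $Q(D)$ contains a crossing arc.

\begin{lem}\label{winding}
If two crossing arcs $\gamma,\gamma'$ have at most $m$ common points, then $|\omega(\gamma)-\omega(\gamma')|\leq m+1$.
\end{lem}

\begin{proof}
Fix a lift of $\gamma$ to the strip $\mathbb R\times[0,1/2]$. There are at least $|\omega(\gamma)-\omega(\gamma')|-1$ lifts of $\gamma'$ that have one end on each side of it. Each of them meets it, and these lifts are pairwise disjoint.
\end{proof}

\subsection{Simultaneous transports}

Let $D_1,\dots,D_m$ be discs with collars $A_1,\dots,A_m$ and transports $\varphi_1^t,\dots,\varphi_m^t$. We say that $A_i$ is \emph{free} in this family if a nonempty open set of its radii is disjoint from all the $A_j$, $j\neq i$. If the circles $\partial D_j$ are pairwise transverse, all the collars are free as soon as they are thin enough.

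\begin{prop}\label{force}
Assume that $A_i$ is free, and that some curve $w$ is disjoint from all the collars. Let $u,v$ be curves. There is a number $M$ with the following property. Let $(t_1,\dots,t_m)\in\mathbb R^m$ satisfy $t_i\geq M$, and put
\[\Phi=\varphi_1^{t_1}\circ\dots\circ\varphi_m^{t_m},\qquad \psi=\varphi_1^{t_1}\circ\dots\circ\varphi_{i-1}^{t_{i-1}}.\]
Then each geodesic from $u$ to $\Phi(v)$ has a vertex in $Q(\psi(D_i))$.
\end{prop}

The point is that $M$ does not depend on the other amplitudes.

\begin{proof}
By Sard's theorem, there is a radius $\alpha$ of $A_i$ that misses the other collars and is transverse to $u$ and $v$. Put
\[n=\#(u\cap\alpha)+\#(v\cap\alpha),\qquad L=d(u,w)+d(w,v),\]
and $M=2L+2n+3$. Since $\Phi$ fixes $w$, we have $d(u,\Phi(v))\leq L$.

Write $\Phi=\psi\circ\varphi_i^{t_i}\circ\chi$. The maps $\psi$ and $\chi$ fix $\alpha$ pointwise, so the curves $u'=\psi^{-1}(u)$ and $v'=\chi(v)$ meet $\alpha$ in at most $n$ points. By Lemma~\ref{winding}, their crossing arcs in $A_i$ satisfy $|\omega|\leq n+1$. Hence the crossing arcs of $\varphi_i^{t_i}(v')$ satisfy $\omega\geq t_i-n-1$.

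Assume that a geodesic from $u$ to $\Phi(v)$ avoids $Q(\psi(D_i))$. Its image by $\psi^{-1}$ is a path of length at most $L$ from $u'$ to $\varphi_i^{t_i}(v')$ that avoids $Q(D_i)$. Choose a crossing arc in each of its vertices. By Lemma~\ref{winding}, consecutive windings differ by at most $2$. So $t_i-2n-2\leq2L$, a contradiction.
\end{proof}

\subsection{Effect of thin transports on the depth}

The disc $\psi(D_i)$ can be very different from $D_i$. The next lemma shows that it is at least as deep, provided that the collars avoid a certain finite set. The argument adapts the comparison between $\Gamma$ and curve graphs of punctured surfaces made in \cite{BHW}.

\begin{lem}\label{invisible}
Let $D$ be a disc whose boundary $\gamma$ is transverse to $o$. Let $P\subset S\setminus(o\cup\gamma)$ be a finite set with at least two points in each component of $S\setminus(o\cup\gamma)$. If a diffeomorphism $\psi$ is isotopic to the identity relative to $P$, then $\dep(\psi(D))\geq\dep(D)$.
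\end{lem}

\begin{proof}
Choose a complete hyperbolic metric of finite area on $S\setminus P$. The circle $\gamma$, and each curve that misses $P$, is essential and non peripheral in $S\setminus P$. We denote by $c^*$ the geodesic representative of such a circle $c$. Note that $\psi(\gamma)^*=\gamma^*$, and let $D^*$ be the disc bounded by $\gamma^*$ in $S$.

The circles $o$ and $\gamma$ are not isotopic and form no bigon in $S\setminus P$. So they are in minimal position, as are $o^*$ and $\gamma^*$. By uniqueness of the minimal position of a pair \cite[Proposition 1.7 and Lemma 2.9]{FM}, some diffeomorphism of $S$ sends $o$ to $o^*$ and $\gamma$ to $\gamma^*$. Therefore $\dep(D)=d(o^*,Q(D^*))$.

Let $o=a_0,a_1,\dots,a_k$ be a path in $\Gamma$ with $a_k\in Q(\psi(D))$. By (E1) we can assume that these curves miss $P$. Geodesics minimize intersections, so $a_j^*$ and $a_{j+1}^*$ are equal or adjacent. The curve $a_k^*$ is disjoint from $\gamma^*$ and is not null-homotopic in $S$, so $a_k^*\in Q(D^*)$. Hence $\dep(D)\leq k$.
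\end{proof}

\section{The boundary is an absolute retract}\label{AR}

Let $(U_i)$ be an open cover of a space. We say that $i$ and $j$ are \emph{neighbors} if $U_i\cap U_j\neq\emptyset$, and that the cover is \emph{star-finite} if each index has finitely many neighbors. This section is devoted to the following theorem, in which the multiplicity of the cover need not be bounded.

\begin{ths}\label{approx}
There is a constant $K$ with the following property. Let $(U_i)$ be a countable star-finite cover of a metric space $Y$ by nonempty open sets. Let $\xi_i\in\bd$ and $R_i\in\mathbb R$ be such that
\[(\xi_i|\xi_j)\geq\max\{R_i,R_j\}+K\qquad\text{whenever $i$ and $j$ are neighbors.}\]
Then there is a continuous map $f:Y\to\bd$ such that, for each $y\in Y$, some index $i$ satisfies
\[y\in U_i\qquad\text{and}\qquad(f(y)|\xi_i)\geq R_i-K.\]
\end{ths}

We will take $K=\max\{K_2+3+2\delta,\ C+3+4\delta\}$. We assume that the indices are positive integers, and we put $J=\{i: R_i\geq0\}$. A \emph{simplex} is a nonempty set $\sigma\subset J$ such that $\bigcap_{j\in\sigma}U_j\neq\emptyset$. Each simplex is finite, and each index belongs to finitely many simplices.

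\subsection{Construction of the map}

\subsubsection{The discs}
For $i\in J$, choose a curve $v_i$ that does not contain $x$ and such that
\[(v_i|\xi_i)\geq R_j+K\qquad\text{for each neighbor $j$ of $i$, including $j=i$.}\]
In particular $d(o,v_i)\geq R_i+K_2$. Lemma~\ref{exists} gives a disc $D_i$, with $x$ in its interior, such that $v_i\in Q(D_i)$. We perturb these discs one after the other, so that each $\partial D_i$ is in general position with respect to $o$ and to the boundaries of the discs of its neighbors. By (E1) this changes each depth by at most $2$, so
\begin{equation}\label{depthR}
|\dep(D_i)-R_i|\leq3.
\end{equation}
If $i,j\in J$ are distinct neighbors, then
\begin{align*}
(v_i|v_j)&\geq\max\{R_i,R_j\}+K-2\delta\\
&\geq\max\{\dep(D_i),\dep(D_j)\}+K_2.
\end{align*}
By Corollary~\ref{star}, for each simplex $\sigma$ we can choose a curve $w_\sigma$ disjoint from $\bigcup_{j\in\sigma}D_j$.

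\subsubsection{The collars}
For $i\in J$, choose a finite set $P_i$ as in Lemma~\ref{invisible} for the disc $D_i$, disjoint from $\partial D_j$ for each neighbor $j\in J$ of $i$. Choose also a closed neighborhood $N_i$ of a point of $\partial D_i$, disjoint from $\partial D_j$ for each such neighbor $j\neq i$. Then choose for each $j\in J$ a collar $A_j$ of $D_j$, so thin that:
\begin{itemize}
\item $A_j$ misses $w_\sigma$ for each simplex $\sigma$ that contains $j$;
\item $A_j$ misses $P_i$ and $N_i$ for each neighbor $i\in J\setminus\{j\}$ of $j$;
\item a nonempty open set of radii of $A_j$ is contained in $N_j$.
\end{itemize}
These are finitely many conditions on each collar. For each simplex $\sigma$, all the collars of the family $(A_j)_{j\in\sigma}$ are free.

\subsubsection{The amplitudes}
Fix a point $\eta\in\bd$. For $i\in J$, choose a curve $b_i$ such that
\begin{equation}\label{bi}
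(b_i|\eta)\geq R_i+2d(o,w_\sigma)\qquad\text{for each simplex $\sigma$ that contains $i$.}
\end{equation}
For each such $\sigma$, apply Proposition~\ref{force} to the family $(D_j)_{j\in\sigma}$ in increasing order, with $u=o$, $v=b_i$ and $w=w_\sigma$. Let $M_i$ be the largest of the resulting numbers.

Since the cover is locally finite, there are continuous functions $\tau_i:Y\to[0,1]$, with $\tau_i$ supported in $U_i$, such that $\max_i\tau_i(y)=1$ for each $y$. We define
\[\Phi_y=\prod_{j\in J}\varphi_j^{M_j\tau_j(y)},\qquad f(y)=\Phi_y(\eta),\]
where the factors are written from left to right by increasing index. On each $U_i$, only finitely many factors differ from the identity. So $y\mapsto\Phi_y$ is continuous for the uniform topology, and $f$ is continuous by Lemma~\ref{continuity}.

\subsection{Proof of Theorem \ref{approx}}

Let $y\in Y$, and choose $i$ with $\tau_i(y)=1$. If $i\notin J$ there is nothing to prove, because Gromov products are non negative. So assume that $i\in J$. Let $\sigma=\{j\in J: y\in U_j\}$, and write $w=w_\sigma$ and $\Phi=\Phi_y$. Let $\psi$ be the product of the factors of $\Phi$ of index less than $i$.

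Scaling the amplitudes to zero gives an isotopy from $\psi$ to the identity relative to $P_i$. By Lemma~\ref{invisible} and \eqref{depthR},
\[\dep(\psi(D_i))\geq\dep(D_i)\geq R_i-3.\]
All the factors of $\Phi$ fix $w$, so $w$ belongs both to $Q(D_i)$ and to $Q(\psi(D_i))$. By Proposition~\ref{force}, a geodesic from $o$ to $\Phi(b_i)$ has a vertex $z\in Q(\psi(D_i))$. We get five estimates.
\begin{itemize}
\item $(\Phi(\eta)|\Phi(b_i))\geq(\eta|b_i)-d(o,\Phi(o))\geq R_i$. This follows from \eqref{bi}, since $d(o,\Phi(o))\leq2d(o,w)$.
\item $(\Phi(b_i)|z)=d(o,z)\geq R_i-3$.
\item $(z|w)\geq R_i-3-C$, by Proposition~\ref{qconvex} for $\psi(D_i)$.
\item $(w|v_i)\geq R_i-3-C$, by Proposition~\ref{qconvex} for $D_i$.
\item $(v_i|\xi_i)\geq R_i$.
\end{itemize}
Together they give $(f(y)|\xi_i)\geq R_i-3-C-4\delta\geq R_i-K$. \qed

\subsection{Application: a retraction onto the boundary}

We now use a cover of the kind introduced by Dugundji \cite{Du}.

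\begin{proof}[Proof of Proposition \ref{prop:retract}]
The subset $X=\bd$ is closed in $E$, because it is complete. Cover $Y=E\setminus X$ by the open balls of center $y$ and radius $\dist(y,X)/3$. Since $Y$ is a separable metric space, this cover has a countable star-finite open refinement $(U_i)$, see \cite[Section 5.3]{En}. Put $d_i=\dist(U_i,X)$. Then $d_i>0$ and $\diam U_i\leq d_i$.

Choose $\xi_i\in X$ with $\dist(\xi_i,U_i)\leq2d_i$, so that $\|y-\xi_i\|\leq3d_i$ for all $y\in U_i$. Define $R_i$ by
\[e^{-\varepsilon(R_i+K)}=18d_i.\]
If $i$ and $j$ are neighbors, then $d_j\leq2d_i$ and $\rho(\xi_i,\xi_j)\leq3d_i+3d_j\leq9d_i$. By \eqref{visual} we get $(\xi_i|\xi_j)\geq R_i+K$, and by symmetry $(\xi_i|\xi_j)\geq R_j+K$.

Let $f:Y\to X$ be given by Theorem~\ref{approx}. For $y\in Y$ and $i$ as in that theorem, we have $\rho(f(y),\xi_i)\leq18e^{2\varepsilon K}d_i$. Hence
\[\|f(y)-y\|\leq\Lambda\dist(y,X),\qquad\text{with }\Lambda=3+18e^{2\varepsilon K}.\]
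Extend $f$ by the identity on $X$. For $\xi\in X$ and $y\in E$ we have
\begin{equation}\label{lip}
\|f(y)-\xi\|\leq(1+\Lambda)\|y-\xi\|,
\end{equation}
so $f$ is also continuous at the points of $X$.
\end{proof}

Each separable metric space embeds isometrically in a separable Banach space. Therefore $\bd$ is an absolute retract.

\begin{proof}[Proof of Corollary \ref{cor:balls}]
For a ball of center $\xi$, use the homotopy $(\zeta,t)\mapsto f((1-t)\zeta+t\xi)$ and the inequality \eqref{lip}.
\end{proof}

\section{Discrete approximation and the Main Theorem}\label{DAP}

We will move a compact subset of $\bd$ away from another one by a diffeomorphism that is uniformly close to the identity. The distance obtained depends only on the size allowed for the diffeomorphism. The way we deduce the discrete approximation property from this is modelled on the argument of Dobrowolski and Toru\'nczyk for topological groups \cite{DT}.

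Fix a curve $e$ disjoint from $o$. For each $k\geq1$, cut $e$ into an even number $N_k\geq4$ of consecutive short arcs $e_{k,1},\dots,e_{k,N_k}$, and let $V_k$ be the set of their ends. Thicken $e_{k,j}$ to a disc $D_{k,j}$ that contains it in its interior, and choose a collar $A_{k,j}$. We call this family the $k$-th \emph{chain}. Taking the discs thin and in general position, and then the collars thin, we can ensure the following.
\begin{itemize}
\item Each $D_{k,j}\cup A_{k,j}$ misses $o$ and has diameter at most $1/k$.
\item In one chain, two distinct collars whose indices $j$ have the same parity are disjoint.
\item In the family formed by the chains $k-1$, $k$ and $k+1$, the collars of the $k$-th chain are free, and no collar meets $V_k$.
\end{itemize}
(The chain $0$ is empty.)

Let $T_k^t$ be the product of the transports of amplitude $t$ along all the discs of the $k$-th chain, those of odd index being written first. It moves each point of $S$ by at most $2/k$. Fix a continuous function $\tau:\mathbb R\to[0,1]$ equal to $1$ on $[-1/2,1/2]$ and to $0$ outside $(-1,1)$. For $s\geq1$ and $M\geq0$, put
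\[\Psi_{s,M}=T_1^{M\tau(s-1)}\circ T_2^{M\tau(s-2)}\circ T_3^{M\tau(s-3)}\circ\cdots\]
At most two factors differ from the identity, and their indices are larger than $s/2$. So $\Psi_{s,M}$ moves each point of $S$ by at most $8/s$, for every $M$. It fixes $o$, and so it preserves the Gromov product.

\begin{lem}\label{separate}
Let $k\geq1$ and $r_k=K_{N_k}+2\delta$. Let $F,F'$ be compact subsets of $\bd$. For all sufficiently large $M$, we have
\[(\Psi_{s,M}(\xi)|\xi')\leq r_k\qquad\text{whenever }\xi\in F,\ \xi'\in F'\text{ and }|s-k|\leq1/2.\]
\end{lem}

\begin{proof}
By compactness, there is a finite set $B$ of curves such that each $\xi\in F\cup F'$ satisfies $(b|\xi)\geq r_k$ for some $b\in B$. Consider the family formed by the chains $k-1$, $k$ and $k+1$. We take $M$ so large that Proposition~\ref{force} applies, with $w=o$, to each disc of the $k$-th chain and each pair of curves of $B$.

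Let $\Psi=\Psi_{s,M}$, and assume that $(\Psi(\xi)|\xi')>r_k$. Choose $b,b'\in B$ for $\xi$ and $\xi'$. Then $(\Psi(b)|b')\geq r_k-2\delta=K_{N_k}$. Fix a geodesic from $b'$ to $\Psi(b)$. Since $\tau(s-k)=1$, it has for each $j$ a vertex
\[z_j\in Q(\psi_j(D_{k,j})),\]
where $\psi_j$ is the product of the transports written to the left of the one along $D_{k,j}$. By the triangle inequality, two points of a geodesic have Gromov product at least that of its ends. So $(z_j|z_l)\geq K_{N_k}$ for all $j,l$.

Each $\psi_j$ is isotopic to the identity relative to $V_k$. Therefore the arcs $\psi_j(e_{k,j})$ form a loop homotopic to $e$. So the union of the discs $\psi_j(D_{k,j})$ is connected and is not contained in a disc. But these discs miss $o$, so they have depth zero. This contradicts Proposition~\ref{merge}.
\end{proof}

\begin{prop}\label{discrete}
The space $\bd$ has the discrete approximation property.
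\end{prop}

\begin{proof}
Let $\mathcal U$ be an open cover of $\bd$. By Lemma~\ref{continuity}, we can cover $\bd$ by open sets $W$ with the following property: there are $s_W\geq1$ and $U\in\mathcal U$ such that $h(W)\subset U$ for each diffeomorphism $h$ that moves points by at most $8/s_W$. Averaging the numbers $s_W$ by a partition of unity, we get a continuous function $s:\bd\to[1,\infty)$ such that each $\xi$ lies in some $W$ with $s(\xi)\geq s_W$. Hence, for every $M$, the map
\[G_M(\xi)=\Psi_{s(\xi),M}(\xi)\]
is $\mathcal U$-close to the identity. It is continuous by Lemma~\ref{continuity}.

Let $f_n:I^\infty\to\bd$ be continuous maps. We define $g_n=G_{M_n}\circ f_n$ by induction on $n$. The function $s$ is bounded on $F=f_n(I^\infty)$. So we can choose $M_n$ such that the conclusion of Lemma~\ref{separate} holds for $F$, for $F'=\bigcup_{m<n}g_m(I^\infty)$, and for all $k\leq1+\max_Fs$.

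Assume that the images of the $g_n$ do not form a discrete family. Then there are $\zeta\in\bd$, indices $m_l<n_l$, and points $\xi_l\in f_{n_l}(I^\infty)$ and $\xi'_l\in g_{m_l}(I^\infty)$ such that
\[\xi'_l\to\zeta\quad\text{and}\quad h_l(\xi_l)\to\zeta,\qquad\text{where }h_l=\Psi_{s(\xi_l),M_{n_l}}.\]
In particular $(h_l(\xi_l)|\xi'_l)\to\infty$. By the choice of $M_{n_l}$, this product is at most $r_{k_l}$, where $k_l$ is an integer nearest to $s(\xi_l)$. So $s(\xi_l)\to\infty$. Then $h_l^{-1}$ converges uniformly to the identity, and Lemma~\ref{continuity} gives $\xi_l=h_l^{-1}(h_l(\xi_l))\to\zeta$. This contradicts the continuity of $s$ at $\zeta$.
\end{proof}

\begin{MT}
For each closed orientable surface of genus at least one, $\bd$ is homeomorphic to $\ell^2$.
\end{MT}

\begin{proof}
The space $\bd$ is separable and completely metrizable (section~\ref{basic}). It is an absolute retract (section~\ref{AR}), and it has the discrete approximation property (Proposition~\ref{discrete}). So Toru\'nczyk's theorem applies.
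\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
The space $\ell^2$ is contractible and homogeneous. By theorems of Anderson \cite{An1,An2}, it is homeomorphic to $\mathbb R^{\mathbb N}$, and to the complement of any countable union of compact subsets of $\mathbb R^{\mathbb N}$. Each Polish space is homeomorphic to a closed subset of $\mathbb R^{\mathbb N}$.
\end{proof}

\appendix
\section*{Appendix. Continuity of the action on the boundary}

\begin{proof}[Proof of Lemma \ref{continuity}]
Let $R>0$, and choose a curve $c$ with $(c|\xi)\geq R$. For $n$ large, we have $(c|\xi_n)\geq R-\delta$. By (E1), we also have $d(h_n(c),h(c))\leq2$ and $d(h_n(o),h(o))\leq2$. Therefore
\[(h(c)|h_n\xi_n)_{h(o)}\geq(h_n(c)|h_n\xi_n)_{h_n(o)}-4=(c|\xi_n)-4\geq R-\delta-4.\]
Since $(h(c)|h\xi)_{h(o)}\geq R$, we get $(h_n\xi_n|h\xi)_{h(o)}\geq R-2\delta-4$. As $R$ is arbitrary, $h_n\xi_n\to h\xi$.
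\end{proof}

\end{document}
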